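\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,tikz}
\usepackage[margin=25mm]{geometry}
\usepackage{enumitem,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\poly}{\mathsf{poly}}

\title{Hitting topological minors in time $2^{\poly(k)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a graph $G$ and an integer $k$, the \textsc{$\F$-Topological Minor Deletion} problem asks for at most $k$ vertices that meet every subdivision in $G$ of a graph from the finite family $\F$. Fomin, Lokshtanov, Panolan, Saurabh, and Zehavi [STOC 2020] proved that the problem is fixed-parameter tractable, with no explicit bound on the dependence on $k$.

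We show that there is an absolute constant $c$ such that, for every $\F$, the problem can be solved on $n$-vertex graphs in time $2^{O_\F(k^c)}n^c$, even with vertex weights. A uniform bound of this form was recently obtained for minors by Gorsky, Seweryn, and Wiederrecht from their polynomial Homogeneous Wall Lemma. For topological minors one must also deal with large clique minors that survive the deletion. With exponents depending on $\F$, our algorithm extends to colorful topological minors. In particular, edge deletion to every immersion-closed class can be solved in time $2^{\poly(k)}n^{O(1)}$.
\end{abstract}

\section{Introduction}

Most algorithms from the theory of graph minors rest on one dichotomy: a graph of large treewidth contains a large \textsl{flat wall} or a large \textsl{clique minor}. The \textsl{Irrelevant Vertex Technique} of Robertson and Seymour \cite{RS95} uses either outcome to simplify the instance. A programme is under way to find out how efficient this technique can be made.

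Its standard test case is the deletion of $k$ vertices to reach a fixed minor-closed class. Sau, Stamoulis, and Thilikos \cite{SST22} solved this problem in time $2^{\poly(k)}n^3$, and Morelle, Sau, Stamoulis, and Thilikos \cite{MSST24} in time $2^{\poly(k)}n^2$. In both algorithms the degree of $\poly(k)$ depends on the class. Gorsky, Seweryn, and Wiederrecht \cite{GSW26} traced this dependence to the homogenisation of flat walls and removed it, obtaining time $2^{O(k^{16})}n^2$ for every class.

\paragraph{The price of clique minors.}
These algorithms need little from the second half of the dichotomy, since a large enough clique minor shows that there is no solution. This fails for topological minors: a cubic graph can have arbitrarily large clique minors and contains no subdivision of $K_5$. Indeed, \cite{GSW26} points to the following problem as a rare example in which the clique case is difficult.

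\medskip\noindent
\textsc{$\F$-Topological Minor Deletion}\\
\textbf{Input:} A graph $G$, a set $D\subseteq V(G)$, non-negative vertex weights $w$, and an integer $k$.\\
\textbf{Objective:} Among the sets $S\subseteq D$ with $|S|\le k$ such that $G-S$ contains no subdivision of a graph from $\F$, find one of minimum weight, or report that there is none.
\medskip

The case $k=0$ is the topological subgraph problem, solved in cubic time by Grohe, Kawarabayashi, Marx, and Wollan \cite{GKMW11}. For $D=V(G)$ and unit weights, Golovach, Stamoulis, and Thilikos \cite{GST23b} proved fixed-parameter tractability on planar graphs. Fomin, Lokshtanov, Panolan, Saurabh, and Zehavi \cite{FLPSZ20} then gave an algorithm for all graphs with running time $f(\F,k)\,n^4$, for a computable function $f$. To our knowledge, no bound of the form $2^{\poly(k)}n^{O(1)}$ was known, even with a degree depending on $\F$.

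One obstacle is that the natural recursion cuts the graph at separators whose size $t$ grows with $k$. Recording all linkages on such a separator allows for doubly exponentially many states. Moreover, preserving all these linkages requires walls of order exponential in $t$ \cite{AKKLST11}. So the obstacle persists even with the recent bound $2^{\poly(t)}$ on the linkage function \cite{CGKTW26}.

\subsection{Our result}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for every finite family $\F$ of graphs, \textsc{$\F$-Topological Minor Deletion} can be solved deterministically in time $2^{O_\F(k^c)}n^c$.
\end{theorem}

Since \textsc{Vertex Cover} is a special case, the Exponential Time Hypothesis rules out $c<1$.

Our proof also handles colours. As in \cite{GSW26}, a \emph{$q$-colorful graph} assigns to each vertex a subset of $\{1,\dots,q\}$. In a subdivision of a colorful graph $H$, we require every branch vertex to carry all colours of the vertex of $H$ that it represents.

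\begin{theorem}\label{thm:colour}
For every finite family $\F$ of $q$-colorful graphs there is a constant $c_\F$ such that \textsc{$\F$-Topological Minor Deletion} on $q$-colorful graphs can be solved deterministically in time $2^{O(k^{c_\F})}n^{c_\F}$.
\end{theorem}

\subsection{Algorithmic consequences}

Every proper minor-closed class is defined by finitely many excluded topological minors. Hence Theorem~\ref{thm:main} includes weighted vertex deletion to every such class. Giving each terminal a private colour, Theorem~\ref{thm:colour} includes the problem of deleting $k$ vertices so as to make a given instance of \textsc{$\ell$-Disjoint Paths} infeasible, for every fixed $\ell$.

A third application concerns immersions. Single-exponential algorithms for edge deletion were known when the excluded graphs are connected and one of them is planar and subcubic \cite{GPRTW21}.

\begin{corollary}
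For every immersion-closed class $\mathcal G$ of loopless multigraphs, a lightest set of at most $k$ edges whose deletion yields a member of $\mathcal G$ can be found in time $2^{\poly(k)}n^{O(1)}$, where $n$ is the size of the input.
\end{corollary}
\begin{proof}
By \cite{RS10}, the class is defined by finitely many excluded immersions $H$. Let each have at most $\ell$ edges. Replace every vertex of $G$ by $\ell+1$ undeletable copies and colour one of them. Replace every edge $uv$ by a deletable vertex adjacent to all copies of $u$ and $v$. In each $H$, colour all vertices and then subdivide every edge once. An immersion of $H$ yields a colour-respecting subdivision in which each path uses private copies of its inner vertices. Conversely, such a subdivision projects to edge-disjoint walks and hence to an immersion. Now apply Theorem~\ref{thm:colour}.
\end{proof}

\subsection{A short overview of the proof}

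We shrink the set $D$ until it has $2^{\poly(k)}$ elements and finish by brute force. The shrinking uses recursive understanding \cite{KT11,GKMW11,CCHPP16} and has three ingredients.

\paragraph{Step 1: Flat walls.}
We show that a flat wall of order $O(k^2)$ with boundedly many apices has a vertex that stays irrelevant after any $k$ deletions. Colouring the cells of the wall does not suffice here, because the edges at a branch vertex may be spread over many cells. As in \cite{GST23b}, we instead record what whole subwalls can realise. We then move a piece of a subdivision from one subwall to a distant one through a bent corridor. That non-rectangular regions are the key to uniform bounds is the insight of \cite{GSW26}, although we do not use their theorem.

\paragraph{Step 2: Few behaviours.}
We show that graphs with a boundary of size $t$ have only $2^{O(t^3)}$ behaviours with respect to topological minors of bounded size. Baste, Sau, and Thilikos \cite{BST23} proved a result of this kind for minors by studying smallest representatives, and we follow their argument when the representative has no large clique minor. Otherwise the representative either splits or is determined by its small subgraphs. The last case is a quantitative version of the first-order definability of linkages in unbreakable graphs with large clique minors \cite{SSSTV24}.

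\paragraph{Step 3: Clique minors.}
If a clique minor survives the deletion, we do not look for an irrelevant vertex. A solution must then meet one of $2^{\poly(k)}$ regions cut off by small separators. Once recursion has reduced each region to $2^{\poly(k)}$ deletable vertices, we can afford to branch.

\section{Preliminaries}

Fix $q\ge0$ and $h\ge2$ such that every member of $\F$ is a $q$-colorful graph with at most $h$ vertices. Put $\eta=\binom h2$. All graphs are simple and $q$-colorful, and the letter $H$ always denotes a graph with at most $h$ vertices. Constants may depend on $q$ and $h$ unless we call them absolute.

A \emph{model} of $H$ in $G$ is a colour-respecting subdivision of $H$ in $G$. We write $H\preceq G$ if there is one. A \emph{solution} of $G$ is a set $S$ such that $H\not\preceq G-S$ for all $H\in\F$.

A model of a fixed graph, with some branch vertices prescribed, can be found in polynomial time. For $q=0$ the degree is absolute \cite{GKMW11}. For $q>0$ one tries all positions of the branch vertices and uses \cite{RS95}. This is the only step in which the exponent of $n$ is not absolute.

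\subsection{Boundaries and contexts}

Let $J$ be a graph with a \emph{boundary} $B\subseteq V(J)$. A \emph{context} is a graph $F$ with $V(F)\cap V(J)=B$. In $F\cup J$, a boundary vertex has its colours from both graphs. Two graphs with boundary $B$ are \emph{equivalent}, written $J\equiv J'$, if
\[
H\preceq F\cup J\iff H\preceq F\cup J'\qquad\text{for all contexts $F$ and all $H$.}
\]
If $(U,V)$ is a separation of $J$, its \emph{sides} $J[U]$ and $J[V]$ get the boundaries $(B\cap U)\cup(U\cap V)$ and $(B\cap V)\cup(U\cap V)$. Replacing a side by an equivalent graph does not change the class of $J$.

A context is \emph{small} if it has at most $h$ vertices outside $B$. There are $2^{O(|B|^2+1)}$ small contexts. Given a model in $F\cup J$, keep only its part in $F$ and suppress the vertices that are neither branch vertices nor boundary vertices. This shows the following.

\begin{observation}\label{obs:small}
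If $H\preceq F\cup J$, then there is a small context $F'$ with $H\preceq F'\cup J$ such that, for every $J'$, every model in $F'\cup J'$ becomes a model in $F\cup J'$ by subdividing edges of $F'$.
\end{observation}

So the class of $J$ is determined by the small contexts. There are finitely many classes for each $B$, and the class of $J$ can be computed in time $2^{O(|B|^2)}n^{O(1)}$.

\subsection{Walls and flatness}

An \emph{$r$-wall}, or wall of order $r$, has $r$ horizontal paths, its \emph{rows}, and $r$ vertical paths, its \emph{columns}; see \cite{KTW18}. Its outer cycle is the \emph{perimeter}. Its \emph{compass} in $G$ is the union of the perimeter and the bridge of the perimeter that contains the rest of the wall.

A \emph{rendition} of a graph $K$ consists of closed disks in the plane, called \emph{cells}, and a subgraph $\sigma(c)$ for each cell $c$. These subgraphs are edge-disjoint and cover $K$. At most three vertices of $\sigma(c)$, its \emph{nodes}, are drawn on the boundary of $c$. Distinct cells meet only in nodes, and a vertex shared by two of the subgraphs is a node of both. We call a wall $W$ \emph{flat} if its compass $K$ has a rendition in which no cycle of $W$ lies in a single $\sigma(c)$.

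The \emph{torso} of a cell $c$ has an edge $xy$, drawn inside $c$, whenever $\sigma(c)$ has a path between the nodes $x$ and $y$ that contains no third node. Suppose some of the graphs $\sigma(c)$ are replaced by torsos. Then disjoint paths with no ends in these cells project to disjoint paths. They can also be lifted back, because any two torso edges of one cell share an end.

Away from the perimeter, the rows and columns of $W$ project to a grid-like plane drawing in which each row meets each column in a path. \emph{Regions} of $W$ refer to this drawing. The \emph{zone} of a region is the union of the graphs $\sigma(c)$ over all cells that meet it. We use two standard facts; see \cite{KTW18,SST24} for background.
\begin{enumerate}[label=(F\arabic*)]
\item Regions separated by six rows or six columns have disjoint zones. Indeed, two cells with a common vertex have at most five nodes.
\item A subwall at distance more than six from the perimeter is flat. Its compass lies in its zone and meets $W$ only in the subwall. This compass contains the zone of every region inside the subwall at distance more than six from the perimeter of the subwall.
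\end{enumerate}

\subsection{Tools}

The first tool is the Flat Wall Theorem. We discard a few outer rows and columns to pass from the definition of flatness in \cite{KTW18} to ours.

\begin{proposition}[Kawarabayashi, Thomas, Wollan \cite{KTW18}]\label{prop:flat}
There is an absolute constant $c_0$ and a polynomial-time algorithm that, given $m$, $r$, a graph $G$, and a wall $W$ of order $c_0m^{24}(m^2+r)$ in $G$, returns either
\begin{enumerate}[label=\roman*)]
\item a $K_m$-minor each of whose branch sets meets at least $m$ rows of $W$, or
\item a set $A$ with $|A|\le c_0m^{24}$ and an $r$-subwall of $W$ that is flat in $G-A$.
\end{enumerate}
\end{proposition}

A set $B$ is \emph{$t$-well-linked} if, for every set $Y$ of at most $t$ vertices, some component of $G-Y$ contains more than $\frac23|B|$ vertices of $B$. The next result is the algorithmic form of the polynomial Grid Theorem for tangles.

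\begin{proposition}[Thilikos, Wiederrecht \cite{TW26}]\label{prop:wall}
There is an absolute constant $c_1$ such that, given $r\ge 3$ and an $r^{c_1}$-well-linked set $B$ in $G$, one can find in time $2^{r^{O(1)}}n^{O(1)}$, with absolute exponents, an $r$-wall $W$ with the following property. If $(X,Y)$ is a separation of order less than $r$ and $Y\setminus X$ contains a row of $W$, then $|B\cap Y|>\frac23|B|$.
\end{proposition}

We also use the following special case of the Linkage Combing Lemma.

\begin{proposition}[Golovach, Stamoulis, Thilikos \cite{GST23a}]\label{prop:comb}
For every $s$ there is a $\lambda$ with the following property. Let a subgraph of $G$ be drawn in a closed annulus $\Delta$, and let it contain all edges at the vertices interior to $\Delta$. Let it contain disjoint concentric cycles $C_1,\dots,C_{2\lambda+1}$, of which the first and last bound $\Delta$. Let it also contain $\lambda$ disjoint paths, called \emph{rails}, that cross these cycles in order and meet each in a path. Then for every linkage $L$ of at most $s$ paths with no end in $\Delta$ there is a linkage $L'$ joining the same pairs such that $L'\setminus\Delta\subseteq L\setminus\Delta$ and $L'$ meets the annulus between $C_\lambda$ and $C_{\lambda+2}$ only in the rails.
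\end{proposition}

\begin{proposition}[Robertson, Seymour {\cite[(5.4)]{RS95}}]\label{prop:generic}
Let $Z\subseteq V(G)$, and let $G$ have a clique minor with at least $2|Z|$ branch sets. Suppose that there is no separation $(X,Y)$ of order less than $|Z|$ with $Z\subseteq X$ and a branch set in $Y\setminus X$. Then any disjoint pairs of vertices of $Z$ can be joined by disjoint paths that meet $Z$ only in their ends.
\end{proposition}

\begin{proposition}[Important separators \cite{Marx06,CLL09}]\label{prop:imp}
Given a vertex $z$, a set $P$, and an integer $p$, consider the connected sets $C\ni z$ with $|N(C)|\le p$ and $N[C]\cap P=\emptyset$. In time $2^{O(p)}n^{O(1)}$ one can compute at most $4^p$ such sets so that every such set is contained in one of them.
\end{proposition}

Finally, fix $m$. Graphs with no $K_m$-minor have bounded average degree \cite{Mader67}, and those of treewidth $x$ contain a wall of order $\Omega(x)$ \cite{DH08}.

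\section{An irrelevant vertex in a flat wall}\label{sec:flat}

We begin with an elementary routing lemma.

\begin{lemma}\label{lem:route}
For every $\lambda$ there is a $\lambda'$ with the following property. In a wall, take $\lambda'$ concentric rectangular cycles and more than $\lambda$ column segments that cross their top sides. Mark at most $\lambda$ inner ends and at most $\lambda$ outer ends of these segments, and pair up the marked ends. If the pairs can be joined by disjoint curves in an annulus, with the same cyclic orders on its two boundaries, then they can be joined by disjoint paths in the union of the cycles and the segments.
\end{lemma}
\begin{proof}
If some curve has both ends on the same boundary, then some such curve cuts off a disk containing no other marked end. Join its ends along the corresponding arc of the cycle nearest to that boundary. Extend the other marked ends on that boundary past this cycle, and repeat. This uses at most $\lambda$ cycles.

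The remaining pairs join inner to outer ends by a cyclic shift. By Menger's theorem and planarity, $\lambda$ cycles suffice to move the inner ends to any other segments, preserving their order from left to right. To rotate by one position, move them to the leftmost segments and then lead the first one around the bottom of one cycle to the rightmost segment. At most $\lambda$ rotations and one final move complete the routing.
\end{proof}

\begin{lemma}\label{lem:irr}
For every $a$ there is a $\gamma$ with the following property. Let $A\subseteq V(G)$ with $|A|\le a$, and let $W$ be a flat wall of order $\gamma(k+1)^2$ in $G-A$ with compass $K$. Then there is a vertex $v$ of $W$ such that
\[
H\preceq G-S\ \Longrightarrow\ H\preceq G-S-v\qquad\text{for all $H$ and all $S$ with $|S|\le k$.}
\]
The vertex $v$ depends only on $W$, $K$, and the edges between $K$ and $A$. It can be found in time $2^{O(k)}n^{O(1)}$.
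\end{lemma}
\begin{proof}
Put $s=\eta+a$. Take $\lambda$ from Proposition~\ref{prop:comb} and $\lambda'$ from Lemma~\ref{lem:route}. Put
\[
\beta=10\lambda+\lambda'+30,\qquad u=2(k+h+a+2s)+1.
\]
Divide the wall, away from its perimeter, into horizontal and vertical \emph{lanes} of width $\beta$. By (F1), every vertex lies in the zones of at most two lanes of each direction.

\paragraph{Squares and patterns.}
A \emph{square} is a subwall that is $2u+3$ lanes wide and high. We place squares along the diagonal of $W$, from the top left to the bottom right, each surrounded by its own \emph{margin} one lane wide. The \emph{ports} of a square are the topmost vertices of its inner columns.

A \emph{pattern} is a graph $\pi$ on at most $h+a+\lambda$ vertices that contains $A$ as uncoloured vertices and has a sequence of at most $\lambda$ further distinguished vertices, its \emph{legs}. For a square $Q$, let $Q^A$ consist of the compass of $Q$, the set $A$, and the edges between them. We say that $Q$ \emph{realises} $\pi$ if $Q^A$ has a model of $\pi$ in which the vertices of $A$ represent themselves and the legs are represented by ports, in order from left to right.

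The number of patterns is bounded and a square has $O(k+1)$ rows. So for large $\gamma$ we can place enough squares for $u+1$ of them to realise exactly the same patterns. Let $Q$ be the first of these, call the others \emph{spares}, and let $v$ be a vertex at the centre of $Q$. Finding $v$ takes $(k+1)^{O(1)}$ tests for models with prescribed branch vertices.

\paragraph{A clean region.}
Let $M$ be a model of $H$ in $G-S$. Let $T$ consist of its branch vertices and its vertices in $A$. Then $M-T$ is a linkage $L$ of at most $s$ paths. Call the vertices of $T$ and the ends of these paths \emph{special}. A lane is \emph{clean} if its zone contains no special vertex and no vertex of $S$. Fewer than $u$ lanes of each direction are not clean.

Choose four clean lanes through $Q$: one above, one below, one to the left, and one to the right of the central lanes, none of them an outermost lane of $Q$. They form a rectangular \emph{frame} around a \emph{hole} that contains $v$. Choose also a spare $Q'$ such that all vertical lanes through $Q'$ and its margin are clean. These lanes form the \emph{band} of $Q'$.

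Let $\Omega$ be the disk formed by the frame, the hole, the top lane of the frame continued to the right until it reaches the band, and the band from that lane down to the bottom of the margin of $Q'$ (Figure~\ref{fig:omega}). Outside the hole, $\Omega$ is covered by clean lanes.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.42]
\filldraw[fill=gray!25] (1,8)--(14,8)--(14,-2)--(8,-2)--(8,7.3)--(4,7.3)--(4,5)--(1,5)--cycle;
\filldraw[fill=white] (1.7,5.7) rectangle (3.3,7.3);
\draw[dashed] (0.2,4.2) rectangle (4.8,8.8);
\draw[dashed] (8.7,-1.3) rectangle (13.3,3.3);
\node at (2.5,6.5) {$v$};
\node at (-0.6,6.5) {$Q$};
\node at (11,1) {$Q'$};
\node at (11,5.8) {$\Omega$};
\end{tikzpicture}
\caption{The disk $\Omega$. Its grey part is covered by clean lanes.}\label{fig:omega}
\end{figure}

\paragraph{Combing twice.}
The \emph{outer ring} consists of the $2\lambda+1$ outermost concentric cycles of $\Omega$. Its rails are segments of $\lambda$ inner columns of $Q'$, where they cross the top of $\Omega$. The \emph{inner ring} consists of the $2\lambda+1$ cycles of the frame nearest to the hole. Its rails are segments of $\lambda$ columns crossing its top side. By the choice of $\beta$, the two rings are disjoint.

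Replace the cells that meet either ring by their torsos. Apply Proposition~\ref{prop:comb} to $L$ in the resulting graph minus $S\cup T\cup A$, first in the outer ring and then in the inner ring. The second application adds nothing to the linkage outside the inner ring. We obtain a model that crosses the middle cycle of each ring only along rails. Cut it at one node on each of these crossings. It falls into three parts, which overlap only in the cutting nodes and in $A$:
\begin{itemize}
\item an \emph{inner part}, inside the inner middle cycle, together with its edges to $A$;
\item a \emph{middle part}, between the two middle cycles;
\item an \emph{outer part}, containing everything else.
\end{itemize}
There are no special vertices between the two middle cycles. Hence the middle part consists of disjoint paths that avoid $A$ and pair up the cutting nodes. Projecting them to torsos shows that this pairing is realised by disjoint curves in an annulus.

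\paragraph{Moving the inner part.}
The inner part, together with $A$, is a subdivision of a pattern $\pi$. The vertices of $\pi$ are the branch vertices in the hole, the vertices of $A$, and, as legs, the inner cutting nodes. Extend the legs upwards along their columns to the ports of $Q$ and lift the result from the torsos. By (F2), this shows that $Q$ realises $\pi$. Therefore $Q'$ realises $\pi$ as well.

The compass of $Q'$ avoids $S$, and the vertices of $A\cap S$ are isolated in $\pi$. So after dropping these isolated vertices, the realisation in $Q'$ avoids $S$. It meets the outer part only in $A$.

The margin of $Q'$ contains $\lambda'$ concentric cycles around $Q'$ that lie inside the outer ring and avoid the compass of $Q'$. Extend the legs of the new realisation upwards to these cycles. Extend the outer cutting nodes downwards along their columns to the same cycles. Both sets of ends have the same order as before. By Lemma~\ref{lem:route}, we can join them exactly as the middle part did. All new paths lie in the band, avoid $S$, and meet the outer part only in the cutting nodes.

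The outer part, the new paths, and the realisation in $Q'$ form a model of $H$ that avoids the hole. Lifting it from the torsos gives a model in $G-S-v$.
\end{proof}

\section{Counting boundaried graphs}\label{sec:count}

\begin{theorem}\label{thm:count}
There are constants $C$ and $e$ such that, for every $t\ge1$ and every boundary of size at most $t$, the relation $\equiv$ has at most $2^{Ct^e}$ classes. If $q=0$, one can take $e=3$.
\end{theorem}

Call a boundaried graph \emph{minimum} if no equivalent graph has fewer vertices. Both sides of a separation of a minimum graph are minimum. Let $g(s)$ be the largest number of vertices of a minimum graph with at most $2s$ boundary vertices. It is finite by Observation~\ref{obs:small}. Define
\[
\ell_0=0,\qquad s_i=h+\eta\ell_i+2\eta,\qquad \ell_{i+1}=\ell_i+2g(s_i)+2\qquad(0\le i\le\eta),
\]
and put $s^*=s_\eta$, $m=g(s^*)+s^*+4\eta+1$, and $d=h+\eta\ell_{\eta+1}$.

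A graph is \emph{solid} if it has a $K_m$-minor and, for every $s\le s^*$, each of its separations of order at most $s$ has a side with at most $g(s)$ vertices.

\subsection{Solid graphs}

\begin{lemma}\label{lem:link}
Let $J$ be a solid subgraph of a graph $J^*$, and let $X\subseteq V(J^*)$ satisfy $|X\cap V(J)|+2\eta\le s\le s^*$. Let $A_1,\dots,A_z$, with $z\le2\eta$, be disjoint connected sets in $J^*-X$ such that each $N_{J^*}[A_i]$ contains more than $g(s)$ vertices of $J$. Choose $a_i\in A_i$ for every $i$. Then every pairing of $a_1,\dots,a_z$ is realised by disjoint paths in $J^*-X$.
\end{lemma}
\begin{proof}
At least $m-s\ge2z$ branch sets of the clique minor avoid $X$. If the claim fails, Proposition~\ref{prop:generic} gives a separation $(Y_1,Y_2)$ of $J^*-X$ of order less than $z$, with all $a_i$ in $Y_1$ and a branch set in $Y_2\setminus Y_1$.

Some $A_i$ avoids $Y_1\cap Y_2$, and then $N_{J^*}[A_i]\subseteq Y_1\cup X$. Also, at least $m-s>g(s)$ branch sets avoid $X\cup(Y_1\cap Y_2)$, and they all lie in $Y_2$. So $(Y_1\cup X,Y_2\cup X)$ induces a separation of $J$ of order at most $s$ with more than $g(s)$ vertices on each side. This contradicts solidity.
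\end{proof}

The \emph{sketch} of a graph with boundary $B$ is the set of its subgraphs with at most $d$ vertices. We take these up to colour-preserving isomorphisms that fix each boundary vertex and map non-boundary vertices to non-boundary vertices.

\begin{lemma}\label{lem:sketch}
Solid graphs with the same boundary and the same sketch are equivalent.
\end{lemma}
\begin{proof}
Let $J$ and $J'$ be two such graphs, and let $M$ be a model of $H$ in $F\cup J$. For each of the at most $\eta$ paths of $M$ that represent an edge of $H$, count its inner vertices in $J$. For some $i\le\eta$, none of these counts lies in the interval $(\ell_i,\ell_{i+1}]$. Call a path \emph{short} if its count is at most $\ell_i$, and \emph{long} otherwise.

From each long path keep only two disjoint \emph{arms}. These are an initial and a final segment of its interior, each containing $g(s_i)+1$ vertices of $J$. Let $M_0$ consist of the branch vertices, the short paths, the arms, and the edges that join the arms to the branch vertices. Then $M_0$ has at most $d$ vertices in $J$. Since the sketches agree, we can exchange its part in $J$ for a copy in $J'$, and so we may regard $M_0$ as a subgraph of $F\cup J'$.

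Let $X$ consist of the branch vertices and the vertices of the short paths. Apply Lemma~\ref{lem:link} to $J'\subseteq F\cup J'$ with $s=s_i$, taking the arms as the sets $A_j$ and their vertices next to the branch vertices as the $a_j$. This reconnects all long paths, so $H\preceq F\cup J'$. The converse is symmetric.
\end{proof}

\begin{lemma}\label{lem:solid}
The solid graphs with a boundary of size $t\ge1$ lie in $2^{O(t^d)}$ classes. If $q=0$, they lie in $2^{O(t^2)}$ classes.
\end{lemma}
\begin{proof}
A sketch has $O(t^d)$ possible elements, so the first claim follows from Lemma~\ref{lem:sketch}. Now let $q=0$. Let $J$ be solid with boundary $B$, and let $X_0$ be its set of vertices of degree more than $g(s_0)$.

Suppose that $X_0$ contains a set $X$ of size $h$. For each $x\in X$, add $h-1$ new vertices adjacent exactly to $N_J(x)$. Apply Lemma~\ref{lem:link} with $s=s_0$, taking the $2\eta$ new vertices as singleton sets $A_i$. Identifying each new vertex with its original, we obtain a subdivision of $K_h$ in $J$. So $J$ contains every $H$, and all such graphs form a single class.

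Now suppose that $|X_0|<h$. The graph $J-X_0$ has bounded degree. Sort the connected sets $P$ of at most $d$ vertices in $J-X_0-B$ by the isomorphism type of $J[P\cup X_0]$, with $X_0$ fixed pointwise. There are boundedly many sorts. For each sort, greedily choose disjoint sets of that sort, stopping when $d+1$ have been chosen or when no further set is available. Let $L$ consist of $X_0$ and all vertices within distance $d$ in $J-X_0$ of $B\setminus X_0$ or of a chosen set. Then $|L|=O(t)$.

We claim that $J[L]$ has the same sketch as $J$. Let $R\subseteq J$ have at most $d$ vertices, and let $P$ be a component of $R-X_0$ that is not contained in $L$. Then $P$ avoids $B$ and all chosen sets, so $d+1$ sets of its sort were chosen. One of them avoids $R$ and can replace $P$. Repeating this moves $R$ into $J[L]$. There are $2^{O(t^2)}$ possible graphs $J[L]$, and Lemma~\ref{lem:sketch} completes the proof.
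\end{proof}

\subsection{Splitting the other graphs}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $e=3$ if $q=0$, and $e=d+1$ otherwise. Let $J$ be a minimum graph that is not solid and has a boundary $B$ of size $t$, where $t$ exceeds a sufficiently large constant $t_0$. We claim that $J$ has a separation of order at most $t$ whose sides have boundaries of sizes $t_1,t_2\in[1,t-1]$ with
\begin{equation}\label{eq:split}
t_1^e+t_2^e\le t^e-\tfrac12t^{e-1}.
\end{equation}

\paragraph{Case 1: Some separation of order at most $s\le s^*$ has more than $g(s)$ vertices on each side.}
Both sides are minimum, so each has more than $2s$ boundary vertices. Thus each side has more than $s$ vertices of $B$ outside the separator. It follows that $t_1,t_2\le t-1$ and $t_1+t_2\le t+2s^*$. By convexity, $t_1^e+t_2^e\le(t-1)^e+(2s^*+1)^e$, which gives \eqref{eq:split} for large $t$.

\paragraph{Case 2: $J$ has no $K_m$-minor.}
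We show that $J$ has treewidth $O(\sqrt t)$. Otherwise \cite{DH08} and Proposition~\ref{prop:flat} give a set $A$ of size at most $c_0m^{24}$ and a flat wall in $J-A$ whose order is a large multiple of $\sqrt t$. This wall contains more than $t$ flat subwalls with disjoint compasses, each large enough for Lemma~\ref{lem:irr} with $k=0$.

One of these compasses avoids $B$. Attaching a context changes neither this compass nor its edges to $A$. So Lemma~\ref{lem:irr} gives a vertex $v\notin B$ with $J-v\equiv J$, contradicting that $J$ is minimum.

Hence $J$ has a separation of order $O(\sqrt t)$ that splits $B$ so that $t_1,t_2\le3t/4$. Since $2(3/4)^e<1$, we again obtain \eqref{eq:split}.

\paragraph{Counting.}
The class of $J$ is determined by the position of each vertex of $B$ relative to the separation, the order of the separation, and the classes of the two sides. By Lemma~\ref{lem:solid}, induction on $t$, and \eqref{eq:split}, the total number of classes is at most
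\[
2^{O(t^{e-1})}+3^t(t+1)\,2^{C(t^e-t^{e-1}/2)}\le2^{Ct^e},
\]
provided that $C$ is large. We also choose $C$ large enough to cover all boundaries of size at most $t_0$.
\end{proof}

\section{Solutions that leave a clique minor}\label{sec:clique}

From now on $k\ge1$ and $p=k+h^2$. A \emph{piece} of $G$ is a pair $(U,B)$ with $B\subseteq U\subseteq V(G)$ such that all neighbours of $U\setminus B$ lie in $U$.

Fix a piece $(U,B)$ and a wall $W\subseteq G[U]$ of order more than $p$. For $z\in U$ and each of the first $p+1$ rows $P$ of $W$, apply Proposition~\ref{prop:imp} to $z$, $V(P)$, and $p$ in $G[U]$. For the resulting sets $C$, we call the sets $N_{G[U]}[C]$ the \emph{pockets at $z$}. There are at most $(p+1)4^p$ of them.

A set $S$ is \emph{rich} if $G-S$ has a clique minor with $3h^2$ branch sets, each of which meets more than $p$ rows of $W$. This minor need not lie in $U$. For a model $M$, let $Z(M)$ consist of its branch vertices and their neighbours in $M$. Then $|Z(M)|\le h^2$.

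\begin{lemma}\label{lem:pocket}
Let $S$ be a rich solution with $|S|\le k$. Let $S'\subseteq S$ satisfy $S\setminus S'\subseteq U\setminus B$, and let $M$ be a model of some $H\in\F$ in $G-S'$. Then $S\setminus S'$ meets $Z(M)$ or a pocket at a vertex of $B\cup(Z(M)\cap U)$.
\end{lemma}
\begin{proof}
Suppose not, and write $Z=Z(M)$. Then $Z$ lies in $J=G-S$. Choose a separation $(X,Y)$ of $J$ with $Z\subseteq X$ and with a branch set of the clique minor in $Y\setminus X$. Choose it of minimum order and, subject to this, with $X$ minimal. Since $(Z,V(J))$ is a candidate, the order is at most $h^2$. By the minimality of $X$, every component of $J[X\setminus Y]$ meets $Z$.

The set $R=S\cup(X\cap Y)$ has at most $p$ vertices. The branch set in $Y\setminus X$ meets a row that avoids $R$, so this row lies in $Y\setminus X$. Some column also avoids $R$. Therefore every row that avoids $R$ lies in $Y\setminus X$. Let $P$ be such a row among the first $p+1$.

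We claim that no vertex $u\in S\setminus S'$ has a neighbour $x\in X\setminus Y$. Otherwise $x\in U$, because $u\in U\setminus B$. Let $C$ be the component of $G[(X\setminus Y)\cap U]$ that contains $x$. A path from $x$ to $Z$ in $X\setminus Y$ cannot leave $U$ before it meets $B$, so $C$ contains a vertex $z\in Z\cup B$. Moreover, $N_{G[U]}(C)\subseteq R$, and $N_{G[U]}[C]$ avoids $P$. Thus $u$ lies in a pocket at $z$, a contradiction. This proves the claim.

It follows that $M$ can leave $X$ only through $X\cap Y$. It cannot do so at a branch vertex, since $Z\subseteq X$. For each path of $M$ that represents an edge of $H$ and leaves $X$, take its last vertex before it first leaves $X$ and its first vertex after it last returns. This gives disjoint pairs of vertices of $X\cap Y$.

At least $2h^2$ branch sets avoid $X\cap Y$, and they all lie in $Y\setminus X$. By the minimality of the order of $(X,Y)$, Proposition~\ref{prop:generic} applies to $X\cap Y$ in $J[Y]$. So the pairs can be joined in $J[Y]$ by disjoint paths with no inner vertex in $X$. Substituting these paths into $M$ gives a model of $H$ in $G-S$. This is impossible, because $S$ is a solution.
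\end{proof}

\begin{lemma}\label{lem:branch}
Let $D\subseteq U$ and $b\ge\max\{|B|,p\}$. Suppose that every pocket contains at most $x\ge1$ vertices of $D$. In time $(2^{b^2}x)^{O(k)}n^{O(1)}$ one can compute a family $\cS$ of $(2^{b^2}x)^{O(k)}$ subsets of $D$ with the following property. Every rich solution $S$ with $|S|\le k$ and $S\cap U\subseteq D$ contains a solution $S'$ with $S'\setminus U=S\setminus U$ and $S'\cap U\in\cS$.
\end{lemma}
\begin{proof}
We grow $\cS$ as a search forest. Its roots are the subsets of $B\cap D$ of size at most $k$. Consider a node $T$ with $|T|<k$. For every $H\in\F$ and every small context $F'$ on the boundary $B\setminus T$ with $H\preceq F'\cup(G[U]-T)$, fix one model $M'$. For every vertex $u\in D\setminus(B\cup T)$ that lies in $Z(M')$ or in a pocket at a vertex of $B\cup(Z(M')\cap U)$, make $T\cup\{u\}$ a child of $T$. A node has $2^{O(b^2)}x$ children, which gives the stated bounds.

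Given $S$, let $T$ be a maximal node with $S\cap B\subseteq T\subseteq S$, and put $S'=(S\setminus U)\cup T$. Suppose that $S'$ is not a solution. Then $S'\ne S$, and so $|T|<k$. Apply Observation~\ref{obs:small} to the context $G-(U\setminus B)-S'$. It shows that one of the models $M'$ fixed at $T$ can be subdivided to a model $M$ in $G-S'$. This model satisfies $Z(M)\cap U\subseteq Z(M')\cup B$. By Lemma~\ref{lem:pocket}, some child of $T$ is contained in $S$, contradicting the maximality of $T$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:colour}}

\paragraph{Parameters.}
By \cite{Mader67}, there is a constant $a$ such that every graph of average degree at least $a$ has a clique minor of order $3h^2+1$. Take $\gamma$ from Lemma~\ref{lem:irr} for this $a$, enlarged so that $\gamma(k+1)^2>p$. Put
\[
m_1=p+3h^2,\qquad \alpha=c_0m_1^{24},\qquad r_1=(\alpha+k+1)\bigl(\gamma(k+1)^2+14\bigr),
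\]
\[
r=\alpha(m_1^2+r_1),\qquad t=r^{c_1},\qquad b=4t,\qquad Q=k(k+1)\,2^{b+Cb^e},
\]
where $C$ and $e$ come from Theorem~\ref{thm:count}. All of these except $Q$ are bounded by polynomials in $k$ of absolute degree. If $q=0$, so is $\log Q$.

\paragraph{Tasks.}
A \emph{task} is a tuple $(G,U,B,D,j)$, where $(U,B)$ is a piece of $G$ with $|B|\le b$, $D\subseteq U$, and $j\le k$. It concerns the solutions $S$ of $G$ with $|S|\le j$ and $S\cap U\subseteq D$. A \emph{replacement} for $S$ is a solution $S'$ with
\[
S'\setminus U=S\setminus U,\qquad |S'|\le|S|,\qquad w(S')\le w(S).
\]
An \emph{answer} is a set $D'\subseteq D$ with $|D'|\le Q$ such that every solution concerned has a replacement $S'$ with $S'\cap U\subseteq D'$. Given an answer to $(G,V(G),\emptyset,D,k)$, we solve the problem by trying its subsets of size at most $k$.

Let $(U',B')$ be a piece with $U'\subsetneq U$, $|B'|\le b$, and $|D\cap U'|>2Q$. To \emph{shrink} it, we recursively compute an answer $D'$ to $(G,U',B',D\cap U',j)$ and replace $D$ by $(D\setminus U')\cup D'$. An answer to the new task is an answer to the old one.

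\paragraph{Pruning.}
Call a family $\cS$ of subsets of $D$ \emph{sufficient} if every solution concerned has a replacement $S'$ with $S'\cap U\in\cS$. We \emph{prune} such a family as follows. Group its sets $T$ of size at most $j$ by $T\cap B$, by $|T|$, and by the class of $G[U]-T$ with boundary $B\setminus T$. Keep a lightest set from each group.

Exchanging two sets of the same group turns solutions into solutions. So the union of the kept sets is an answer: by Theorem~\ref{thm:count} it has at most $Q$ vertices. Pruning takes time $|\cS|\,2^{O(b^2)}n^{O(1)}$.

\paragraph{The algorithm.}
If $j=0$, return $\emptyset$. Otherwise perform the following steps. Changes to $G$ are local to the current call.

\begin{description}
\item[Step 1: Few deletable vertices.] If $|D|\le4Q$, prune the family of all subsets of $D$ of size at most $j$ and return the result. Otherwise add vertices of $U$ to $B$ until $|B|=b$.

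\item[Step 2: Splitting the boundary.] Look for a separation $(U_1,U_2)$ of $G[U]$ of order at most $t$ with $|B\setminus U_1|,|B\setminus U_2|\le2b/3$. This takes $3^b$ minimum cut computations. If one exists, both sides are proper subsets of $U$ and have at most $2b/3+t<b$ boundary vertices. One side has more than $2Q$ vertices of $D$. Shrink it and return to Step 1.

\item[Step 3: Pockets.] Now $B$ is $t$-well-linked in $G[U]$, since the components left by a balanced separator could be grouped into a separation as in Step 2. Use Proposition~\ref{prop:wall} to find an $r$-wall $W\subseteq G[U]$, and compute all pockets.

A pocket $N[C]$ avoids a row of $W$, so $|B\cap C|<b/3$. It is therefore a piece with boundary $N(C)\cup(B\cap C)$, of size at most $p+b/3\le b$. If some pocket has more than $2Q$ vertices of $D$, shrink it and return to Step 1.

\item[Step 4: The flat wall.] Apply Proposition~\ref{prop:flat} to $W$ with $m_1$ and $r_1$. We do this in the whole graph $G$ and not only in $G[U]$. If it returns a clique minor, then every set of at most $k$ vertices is rich. In that case put $A=\emptyset$ and go to Step 5.

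Otherwise we have a set $A$ with $|A|\le\alpha$ and a flat $r_1$-subwall in $G-A$. Choose in it $\alpha+k$ flat subwalls of order $\gamma(k+1)^2$ with disjoint compasses. If each of these compasses has at least $a$ neighbours in $A$, go to Step 5.

If some compass has fewer, apply Lemma~\ref{lem:irr} to it and its neighbours in $A$. This gives a vertex $v\in U$ such that every solution of $G-v$ of size at most $k$ is a solution of $G$. Conversely, if $S$ is a solution of $G$, then $S\setminus\{v\}$ is a solution of $G-v$. Delete $v$ from $G$, $U$, $B$, and $D$, and return to Step 1.

\item[Step 5: Branching.] Compute the family $\cS$ of Lemma~\ref{lem:branch} with $x=2Q$. For each $y\in A$, recursively compute an answer $D_y$ to
\[
(G-y,\ U\setminus\{y\},\ B\setminus\{y\},\ D\setminus\{y\},\ j-1),
\]
and add to $\cS$ all subsets of $D_y\cup(\{y\}\cap D)$ of size at most $j$. Prune $\cS$ and return the result.
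\end{description}

\paragraph{Correctness.}
It remains to show that the family in Step 5 is sufficient. Let $S$ be a solution concerned by the task. If $S$ contains some $y\in A$, then the answer $D_y$ provides a replacement. If $S$ avoids $A$, it is enough to show that $S$ is rich, for then Lemma~\ref{lem:branch} provides one.

This is immediate if Step 4 found a clique minor. Otherwise at least $\alpha\ge|A|$ of the compasses avoid $S$. Contract each of them to a vertex and consider the bipartite graph between these vertices and $A$. Its average degree is at least $a$, so it has a clique minor of order $3h^2+1$. At most one branch set contains no compass, because $A$ is independent in the bipartite graph. Every compass meets more than $p$ rows of $W$. Hence $S$ is rich.

\paragraph{Running time.}
Each return to Step 1 decreases $|D|$ or $|U|$, so one call has $O(n)$ rounds. Apart from its recursive calls, a call takes time
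\[
2^{r^{O(1)}}\,(2^{b^2}Q)^{O(k)}\,n^{O(1)}.
\]

Put $\mu=|D|-Q$. We claim that a task with $\mu\ge1$ generates at most $|U|\,\mu\,(2\alpha)^j$ calls, itself included. We use induction on $|U|+j$. The claim is clear if the task makes no recursive call.

Let $\mu_1,\mu_2,\dots$ be the values of $\mu$ in the shrinking calls. Let $\mu'$ be the value of $|D|-Q$ when Step 5 is reached, and put $\mu'=0$ if it is not reached. The $i$th shrinking call removes at least $\mu_i$ vertices from $D$, and $\mu_i$ is at most the value of $|D|-Q$ at that moment. Therefore $\mu'+\sum_i\mu_i\le\mu$. Every shrinking call has a smaller set $U$, and the at most $\alpha$ calls of Step 5 have a smaller $j$. So the number of calls is at most
\[
1+(|U|-1)(2\alpha)^j\sum_i\mu_i+\alpha\,|U|\,\mu'\,(2\alpha)^{j-1}\le|U|\,\mu\,(2\alpha)^j,
\]
which proves the claim.

Thus there are at most $n^2(2\alpha)^k$ calls, and the final search tries $Q^{O(k)}$ sets. The total time is $2^{\poly(k)}n^{O(1)}$, which proves Theorem~\ref{thm:colour}. If $q=0$, then $e=3$ and all exponents are absolute, which proves Theorem~\ref{thm:main}. \qed

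\section{Conclusion}

We have shown that hitting topological minors, like hitting minors, is possible in time $2^{\poly(k)}n^{O(1)}$ with degrees that do not depend on the excluded graphs. We have not determined the right degree. Our constant $c$ is large, and for unweighted deletion to minor-closed classes the exponent $16$ of \cite{GSW26} is much better.

Most of the loss comes from the size $b$ of the boundaries. A boundary must be large enough to yield, through the Grid Theorem and the Flat Wall Theorem, a clique minor of order more than $k$. All later costs are exponential in a power of $b$. We do not know whether \textsc{$\F$-Topological Minor Deletion} can always be solved in time $2^{O(k)}n^{O(1)}$. Boundaries of size $O(k)$ would be a natural first step towards this.

In Theorem~\ref{thm:colour}, the degree in $k$ depends on $\F$ only through Lemma~\ref{lem:solid}. That lemma counts the classes of all solid graphs, whereas the algorithm meets only graphs that arise from one fixed graph by $k$ deletions. A count that exploits this restriction might give a uniform degree for colorful patterns, and hence for immersions.

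\end{document}
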